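# On the conductor of eigenvalues of cohomological transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a family of commuting matrices $T_s$ over a finite field, whose entries are the values of a trace function. We prove that every joint eigenvalue $s\mapsto\lambda(s)$ is a linear combination of trace functions of irreducible $\ell$-adic sheaves. Their total complexity is bounded linearly in the complexity of the kernel, independently of the field. No structure beyond commutativity is assumed. We deduce a Ramanujan bound for such eigenvalues, and we show that the characters of every commutative algebra in Kontsevich's category of motivic functions come from sheaves. We also show that the irreducible characters of $G(\mathbf F_q)$ have bounded conductor for every linear algebraic group $G$, uniformly in the characteristic.

## 1. Introduction

This paper concerns the spectra of the operators studied by Fouvry, Kowalski and Michel in [FKM]. A complex $\mathcal K$ on a product of two varieties defines a cohomological transform, which acts on trace functions as the linear operator with kernel $t_{\mathcal K}(x,y)$. For Artin–Schreier and Kummer kernels on the plane, [FKM] bounds the conductor of the output in terms of that of the input. Sawin [QST] extended this to all kernels in all dimensions, with linear bounds.

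These results apply to functions that are already known to come from sheaves. Many important functions are defined instead by a spectral problem, and the first question is whether they come from sheaves at all. Let the kernel depend on a parameter $s$, and put

$$
(T_s\varphi)(x)=\sum_{y}t_{\mathcal K}(s,x,y)\varphi(y). \tag{1.1}
$$

If the $T_s$ commute, a common eigenvector satisfies $T_s\varphi=\lambda(s)\varphi$. The problem is to *show that $\lambda$ is a trace function, and to bound its conductor*.

The simplest example is given by the translations of $\mathbf F_q$, whose eigenvalues are the trace functions of Artin–Schreier sheaves. Two much deeper examples are known.

- For Hecke operators over a function field, the eigenvalues of cusp forms come from Galois representations. This is due to Drinfeld [Dr], L. Lafforgue and, for all reductive groups, V. Lafforgue [La].
- For the class sums of a group $G(\mathbf F_q)$, the eigenvalues are the normalized irreducible characters. These are described by character sheaves when $G$ is reductive [Lu1], unipotent [BD, Bo] or neutrally solvable [Des].

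Kontsevich [Ko, §2] proposed commutative algebras with motivic structure constants as a framework for the Langlands correspondence, with integrable systems as their natural source. Kontsevich and Odesskii [KO] studied such multiplication kernels further.

The constructions of sheaves just mentioned rely on the geometric Satake equivalence or on the structure of the group. Our goal is to show that **commutativity alone suffices**. The precise statement is Theorem 2.3. Section 5 gives the applications, and can be read before the proof.

**Remark 1.1.** (1) The conclusion must allow several sheaves with complex coefficients, as Lusztig's examples [Lu2, §§7, 13] show. For Hecke operators, [La] is more precise than our result. It also treats stacks that are not of finite type, which we do not.

(2) Several ingredients are borrowed. Intersecting a kernel with the graph of Frobenius, and exploiting partial Frobenius maps, are Drinfeld's ideas [Dr], developed in [La]. Sawin and Templier [ST] combine bounds for Betti numbers with a tensor power trick for Hecke operators. Lemma 4.2 is the packing argument of [FKM2], and Lemma 4.4 is in the spirit of the test sheaves of [QST]. We use the partial Frobenius maps only on Grothendieck groups, which is why no commutativity constraint between sheaves is needed.

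**Notation.** We fix a prime $\ell$ not dividing $q$ and an isomorphism $\bar{\mathbf Q}_\ell\simeq\mathbf C$, with respect to which weights are measured. A *complex* is an object of $D^b_c(-,\bar{\mathbf Q}_\ell)$. We allow Weil sheaves in order to normalize weights. We write $\dim$ for the total dimension of the cohomology of a complex of vector spaces.

Throughout, $S=\mathbf A^n$ with $n\ge1$, and $X=\mathbf A^N$. The letter $F$ denotes the morphism of an affine space that raises coordinates to the $q$-th power, and also its base change to any field. *Level $m$* means over $\mathbf F_{q^m}$. Implied constants depend only on $n$ and $N$, unless otherwise indicated.

## 2. Statement of the main result

We first recall the complexity of [QST]. Let $A$ be a complex on an affine space, extended by zero to projective space. Then $c(A)$ is the maximum, over all $j$, of the sum of the Betti numbers of $A$ on a generic linear subspace of dimension $j$. For a middle-extension sheaf on $\mathbf A^1$, the conductor of [FKM] is at most $4c$, by [FKM, Lemma 4.11].

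**Definition 2.1** (Conductor of a function). The *conductor* $\mathbf c(\varphi)$ of $\varphi:\mathbf F_q^n\to\mathbf C$ is the least value of $\sum_i c(\sigma_i)$ over all expressions

$$
\varphi=\sum_i a_i\,t_{\sigma_i},\qquad a_i\in\mathbf C,
$$

where the $\sigma_i$ are geometrically simple perverse sheaves on $S_{\mathbf F_q}$, pure of weight $0$.

Delta functions show that $\mathbf c(\varphi)\le q^n$. By Lemma 4.2, the functions of conductor at most $B$ lie in a finite union of subspaces of dimension at most $B$.

**Definition 2.2** (Commuting kernel). A *commuting kernel* is a mixed complex $\mathcal K$ on $S\times X\times X$ over $\mathbf F_q$ with the following property. For every $m\ge1$, the operators (1.1) of level $m$, indexed by $s\in S(\mathbf F_{q^m})$ and acting on functions on $X(\mathbf F_{q^m})$, commute with each other. An *eigenvalue of level $m$* is a function $\lambda$ on $S(\mathbf F_{q^m})$ such that $T_s\varphi=\lambda(s)\varphi$ for some $\varphi\neq0$ and all $s$.

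Complexes obtained from Artin–Schreier and Kummer sheaves by the six operations are mixed. Kernels on subvarieties are included through extension by zero.

**Theorem 2.3** (Conductor of eigenvalues). *There is a constant $C(n,N)$ such that, for every finite field $\mathbf F_q$, every commuting kernel $\mathcal K$ over $\mathbf F_q$ and every eigenvalue $\lambda:\mathbf F_q^n\to\mathbf C$,*

$$
\mathbf c(\lambda)\le C(n,N)\,c(\mathcal K).
$$

The proof involves all levels at once and gives a form of base change. To state it, call a simple perverse sheaf $\sigma$ on $S_{\bar{\mathbf F}_q}$ *admissible* if it satisfies two conditions:

- $(F^e)^*\sigma\simeq\sigma$ for some $e\ge1$; the least such $e$ is the *period* $e(\sigma)$;
- the isomorphism for $e=e(\sigma)$ can be chosen so that $\sigma$ is pure of weight $0$.

Fix such an isomorphism for each admissible $\sigma$. Let $t_{\sigma,m}$ be the resulting trace function at level $m$ if $e(\sigma)\mid m$, and put $t_{\sigma,m}=0$ otherwise.

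At level $m$, put $(\Pi\varphi)(x)=\varphi(Fx)$, and let $V_\lambda$ be the generalized joint eigenspace of $\lambda$. If $\lambda\circ F=\lambda$, then $\Pi$ preserves $V_\lambda$ (see Section 7), and we put $\mu_m(\lambda)=\operatorname{tr}(\Pi\mid V_\lambda)$. Otherwise we put $\mu_m(\lambda)=0$. Let $\Lambda_m$ be the set of non-zero eigenvalues of level $m$ with $\mu_m(\lambda)\ne0$. It contains every non-zero Frobenius-invariant eigenvalue with $\dim V_\lambda=1$.

**Theorem 2.4** (Base change). *Let $\mathcal K$ be a commuting kernel. There is a finite collection $\mathcal J$ of finite sets of admissible sheaves such that:*

1. *For each $J\in\mathcal J$, we have $\sum_{\sigma\in J}c(\sigma)\le C(n,N)\,c(\mathcal K)$.*
2. *For each $m\ge1$ and $\lambda\in\Lambda_m$, there is $J\in\mathcal J$ such that $\lambda$ is a linear combination of the $t_{\sigma,m}$, $\sigma\in J$.*
3. *For each $J\in\mathcal J$, there are infinitely many $m$ for which some $\lambda\in\Lambda_m$ involves every member of $J$.*

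In (3), we expand $\lambda$ in the non-zero functions $t_{\sigma,m}$ with $\sigma\in\bigcup\mathcal J$, which are linearly independent for large $m$.

At level $1$ we have $\Pi=1$, so $\Lambda_1$ consists of all non-zero eigenvalues. Hence Theorem 2.4 implies Theorem 2.3.

## 3. Diophantine motivation of the proof

This section is only a guide, and is not used later.

The one accessible expression involving the eigenvalues is the trace

$$
\operatorname{tr}(T_{s_1}\cdots T_{s_r})=\sum_\lambda(\dim V_\lambda)\,\lambda(s_1)\cdots\lambda(s_r).
$$

The left side is a trace function on $S^r$. If each $\lambda$ comes from a sheaf, the right side suggests that the underlying complex should be a sum of external products. The obvious complex, obtained by summing over the diagonal of $X$, need not be.

There is another complex with the same trace function at level $1$, obtained by replacing the diagonal with the graph of Frobenius. Its trace function at level $m$ is

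$$
h_{r,m}(s_1,\dots,s_r)=\operatorname{tr}(T_{s_1}\cdots T_{s_r}\Pi). \tag{3.1}
$$

Moving $T_{s_1}$ once around the trace replaces $s_1$ by $Fs_1$, and commutativity returns it to its place. So (3.1) is invariant under Frobenius in each variable separately. This forces a decomposition into external products.

The continuity of cohomological transforms bounds the total complexity of these products by $AC^r$. The factor $A$ depends on $q$, but $C$ does not. An eigenvalue of conductor $B$ should contribute about $B^r$, so letting $r\to\infty$ suggests that $B\le C$.

The difficulty is that trace functions of distinct sheaves can be linearly dependent over a given field. We therefore first confine all the sheaves to a finite set independent of $m$. We then argue at large levels, where these sheaves have independent trace functions, and finally return to level $1$.

## 4. Preliminaries

### 4.1. Continuity and the Riemann Hypothesis

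By its definition, $c(A)$ bounds the sum of the compactly supported Betti numbers of $A$. It is subadditive, and it is at least $1$ if $A\ne0$. It is invariant under shifts and under extensions and automorphisms of the base field. In particular $c(F^*\sigma)=c(\sigma)$ over $\bar{\mathbf F}_q$.

We use the following results of Sawin [QST, Theorems 1.1 and 1.2].

**Proposition 4.1.** (1) *Over any algebraically closed field of characteristic different from $\ell$, let $f:\mathbf A^a\to\mathbf A^b$ be given by polynomials of degree at most $d$. For complexes $A,A'$ on $\mathbf A^a$ and $B$ on $\mathbf A^b$,*

$$
c(A\otimes A')\ll_a c(A)c(A'),\qquad c(f^*B)\ll_{a,b,d}c(B),\qquad c(Rf_!A)\ll_{a,b,d}c(A).
$$

(2) *Let $\sigma,\tau$ be geometrically simple perverse sheaves on $S$, pure of weight $0$, over a field with $Q$ elements. Suppose that they are either equal or not geometrically isomorphic. Then*

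$$
\sum_{s}t_\sigma(s)\overline{t_\tau(s)}=\delta_{\sigma,\tau}+O\big(c(\sigma)c(\tau)Q^{-1/2}\big).
$$

**Lemma 4.2.** (1) *Given finitely many admissible sheaves, the functions $t_{\sigma,m}$ with $e(\sigma)\mid m$ are linearly independent for all large $m$.*

(2) *For each integer $B$, only finitely many admissible sheaves satisfy $c(\sigma)\le B$ and $e(\sigma)\le B$.*

*Proof.* In (1), the Gram matrix is close to the identity by Proposition 4.1(2). For (2), fix a multiple $m$ of $B!$ that is large in terms of $B$ and $n$. The functions $t_{\sigma,m}$ then have norm at most $2$ and mutual distances at least $1$, in a fixed finite-dimensional space. ∎

### 4.2. Partial Frobenius maps

Let $F_i:S^r\to S^r$ be $F$ on the $i$-th factor and the identity on the others. It is a universal homeomorphism, so $F_i^*$ permutes the simple perverse sheaves. The next statement is a variant of Drinfeld's lemma. We prove it because we have no compatibility between the isomorphisms that occur.

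**Lemma 4.3.** *Let $P$ be a simple perverse sheaf on $S^r$ over $\bar{\mathbf F}_q$, whose isomorphism class is fixed by a power of each $F_i^*$. Then $P\simeq\sigma_1\boxtimes\cdots\boxtimes\sigma_r$, where the $\sigma_i$ are simple, uniquely determined, and fixed by a power of $F^*$.*

*Proof.* The factors of an external product of simple perverse sheaves are determined by restriction to general slices. So, by induction, it suffices to factor a simple $P$ on a product $S_1\times S_2$ of affine spaces, assuming $(F\times1)^*P\simeq P$. We may replace $q$ by a power whenever convenient. Thus we may assume that the finitely many varieties below are defined over $\mathbf F_q$.

*A density statement.* Let $Y\subset S_1$ be closed and geometrically irreducible, and let $\xi\in Y(\Omega)$ be a geometric generic point. Then the points $F^j\xi$, $j\ge0$, are dense in $Y_\Omega$.

Indeed, suppose that $\sum c_if_i$ vanishes at all of them, where $c_i\in\Omega$ and the $f_i\in\mathbf F_q[Y]$ are linearly independent. Then $\sum_i c_if_i(\xi)^{q^j}=0$ for all $j$. The $f_i(\xi)$ are independent over $\mathbf F_q$, so their Moore determinant is non-zero and all $c_i$ vanish.

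*Invariant subvarieties are products.* Let $Z\subset S_1\times S_2$ be closed, irreducible and stable under $F\times1$. Let $(\xi,\eta)$ be a geometric generic point of $Z$, and let $Y_1,Y_2$ be the closures of its projections. Then $Z$ contains all $(F^j\xi,\eta)$, hence $Y_1\times\{\eta\}$. So $Z=Y_1\times Y_2$.

In particular, the support of $P$ is a product $Y_1\times Y_2$. The irreducible components of the locus in $Y_1\times Y_2$ where $P$ is not lisse are permuted by $F\times1$, so they are products too. Hence there are smooth dense open sets $U_i\subset Y_i$ such that $P$ is the intermediate extension of a shift of an irreducible lisse sheaf $\mathcal L$ on $U_1\times U_2$.

*The sheaf is a product.* For $u\in U_1(\bar{\mathbf F}_q)$, let $\mathcal L_u$ be the restriction of $\mathcal L$ to $\{u\}\times U_2$. We have $\mathcal L_{Fu}\simeq\mathcal L_u$. Consider the set of pairs $(u,u')$ with $\operatorname{Hom}(\mathcal L_u,\mathcal L_{u'})\ne0$. It is constructible, because this space is dual to the top compactly supported cohomology of $\mathcal L_u\otimes\mathcal L_{u'}^\vee$. It contains the graphs of all $F^j$, so it is dense in $U_1\times U_1$.

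We can therefore choose $u_0$ such that $\mathcal M=\mathcal L_{u_0}$ maps non-trivially to $\mathcal L_u$ for all $u$ in a dense open set. By generic base change, after shrinking $U_1$, the sheaf

$$
\mathcal N=p_{1*}\mathcal Hom(p_2^*\mathcal M,\mathcal L)
$$

is lisse, with non-zero stalks $\operatorname{Hom}(\mathcal M,\mathcal L_u)$. The evaluation map $\mathcal N\boxtimes\mathcal M\to\mathcal L$ is non-zero, hence surjective.

External products of irreducible lisse sheaves are irreducible, since $\pi_1(U_1\times U_2)$ surjects onto $\pi_1(U_1)\times\pi_1(U_2)$. So $\mathcal L\simeq\mathcal N'\boxtimes\mathcal M'$ for some irreducible constituents $\mathcal N'$ of $\mathcal N$ and $\mathcal M'$ of $\mathcal M$. Taking intermediate extensions finishes the proof. ∎

### 4.3. An exact functor that measures complexity

We will need bounds on $S^r$ that are exponential in $r$. The constants of Proposition 4.1 depend on the dimension, so we cannot apply it there directly. The next lemma lets us work in fixed dimension.

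**Lemma 4.4.** *Let $k$ be an algebraically closed extension of $\mathbf F_q$. There are an algebraically closed extension $k'$ of $k$ and a complex $\mathcal G$ on $S_{k'}$, with $c(\mathcal G)\ll1$, such that:*

1. *For every $k$-variety $Y$, the functor $\Phi(A)=Rp_{Y!}(A_{k'}\otimes p_S^*\mathcal G)$, from complexes on $S\times Y$ to complexes on $Y_{k'}$, is exact for the perverse t-structures.*
2. *If $Y$ is a point and $A$ is perverse, then $c(A)\le(n+1)\dim\Phi(A)$.*

*Proof.* Take linear forms $l_0,\dots,l_n,l'$ on $\mathbf P^n$ whose coefficients are algebraically independent over $k$. Let $k'$ be an algebraic closure of the field they generate over $k$. For $0\le j\le n$, put

$$
L_j=\{l_{j+1}=\dots=l_n=0\},\qquad L_j^\circ=L_j-\{l_j=0\}\simeq\mathbf A^j,\qquad f_j=l'/l_j .
$$

Fix a non-trivial additive character $\psi$. Extend $\mathcal L_{\psi(f_j)}[j-n]$ by zero from $L_j^\circ$ to $\mathbf P^n$, and let $\mathcal G_j$ be its restriction to $S$. Put $\mathcal G=\bigoplus_j\mathcal G_j$, so that $\Phi=\bigoplus_j\Phi_j$.

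Up to shift, $\mathcal G_j$ is the direct image with compact support from $S\times\mathbf A^1$ of $\mathcal L_{\psi(zl')}\otimes g^*\delta_0$. Here $g=(zl_j-1,l_{j+1},\dots,l_n)$, and $\delta_0$ is the skyscraper sheaf at the origin. Proposition 4.1(1) gives $c(\mathcal G)\ll1$.

(1) Let $A$ be perverse. Its extension by zero $\bar A$ to $\mathbf P^n\times Y$ is perverse, because the open immersion is affine.

The universal family of $j$-planes is smooth over $\mathbf P^n$. Smooth pullback and restriction to a geometric generic fibre are both exact up to the usual shifts. Hence the restriction of $\bar A[j-n]$ to $L_j^\circ\times Y$ is perverse.

Over the field generated by the coefficients of $l_0,\dots,l_n$, the function $f_j$ is a generic affine function on $L_j^\circ$. So $\Phi_j(A)$ is the geometric generic fibre of the partial Fourier transform of this restriction, shifted by $[-j]$. It is perverse, since the Fourier transform is exact [Lau, 1.3.2.3].

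(2) Put $b_j=\dim R\Gamma_c(L_j^\circ,\bar A)$ and $d_j=\dim\Phi_j(A)$. Excision gives $c(A)\le b_0+\dots+b_n$, and we have $b_0=d_0$. It suffices to prove that

$$
b_j\le d_j+b_{j-1}\qquad(j\ge1), \tag{4.1}
$$

for then every $b_j$ is at most $\dim\Phi(A)$.

Let $M_i$ be the perverse cohomology sheaves of $Rf_{j!}(\bar A|_{L_j^\circ})$ on $\mathbf A^1$. Let $z$ be transcendental over $k'$. The geometric generic fibre of $f_j$ is cut out in $L_j$ by $l'-zl_j=0$ and $l_j\ne0$. It is a generic $(j-1)$-plane minus a generic hyperplane. Therefore

$$
\sum_i\operatorname{rank}M_i=b_{j-1}.
$$

The form $zl'$ is again generic. By exactness of the Fourier transform,

$$
\sum_i\operatorname{rank}\mathrm{FT}(M_i)=d_j .
$$

Now let $M$ be any perverse sheaf on $\mathbf A^1$. Its compactly supported cohomology lies in degrees $0$ and $1$, and $\dim H^1_c(M)\le\operatorname{rank}M$. The space $H^0_c(M)$ is the stalk at $0$ of $\mathcal H^{-1}(\mathrm{FT}(M))$. This sheaf has no punctual sections, so $\dim H^0_c(M)\le\operatorname{rank}\mathrm{FT}(M)$. Since $b_j\le\sum_i\dim R\Gamma_c(\mathbf A^1,M_i)$, this proves (4.1). ∎

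## 5. Examples and applications

### 5.1. A Ramanujan bound, and control of the diagonal

The first part below is an analogue for eigenvalues of the small diagonal principle [FKM, Proposition 5.7]. We write $\|\lambda\|^2=\sum_s|\lambda(s)|^2$.

**Corollary 5.1.** *Let $\lambda$ be an eigenvalue over $\mathbf F_q$ of a commuting kernel $\mathcal K$.*

1. *For all geometrically simple perverse sheaves $\tau$ on $S$ of weight $0$, outside $O(c(\mathcal K))$ geometric isomorphism classes,*
$$
\sum_s\lambda(s)\overline{t_\tau(s)}\ll c(\mathcal K)^2c(\tau)\,q^{-1/2}\|\lambda\| .
$$
2. *If $n=1$, there is a set $E\subset\mathbf F_q$ with $|E|\ll c(\mathcal K)$ such that*
$$
|\lambda(s)|\ll c(\mathcal K)^2\Big(\frac1q\sum_{s'\notin E}|\lambda(s')|^2\Big)^{1/2}\qquad\text{for all } s\notin E .
$$

*Proof.* Write $\lambda=\sum a_it_{\sigma_i}$, where the $\sigma_i$ are geometrically distinct and $\sum c(\sigma_i)\le C\ll c(\mathcal K)$. If $q\ll C^4$, both bounds are trivial; for (1), use $\|t_\tau\|\ll c(\tau)$. So assume that $q/C^4$ is large.

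By Proposition 4.1(2), the Gram matrix of the $t_{\sigma_i}$ differs from the identity by $O(C^2q^{-1/2})$ in operator norm. Hence $\sum|a_i|^2\le2\|\lambda\|^2$. Part (1) follows from the same proposition, for $\tau$ distinct from all the $\sigma_i$.

For (2), let $E$ be the set of supports of the punctual $\sigma_i$. Each other $\sigma_i$ is $\mathcal F_i[1](1/2)$, with $\mathcal F_i$ a middle-extension sheaf of weight $0$. So $|t_{\sigma_i}|\le c(\sigma_i)q^{-1/2}$ everywhere, by [De, 1.8.1]. Omitting $E$ changes the Gram matrix of these functions by $O(C^3/q)$. Their coefficients thus satisfy

$$
\sum|a_i|^2\le2\sum_{s\notin E}|\lambda(s)|^2,
$$

and the Cauchy–Schwarz inequality gives (2). ∎

The proof shows that, outside $E$, a normalized eigenvalue is a combination with bounded coefficients of boundedly many trace functions in the sense of [FKM1]. Linear estimates for trace functions therefore apply to it. One example is the bound of [FKM1] for twisted sums of Fourier coefficients of modular forms.

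### 5.2. Multiplication kernels

**Corollary 5.2.** *Let $\mathcal M$ be a mixed complex on $S^3$. Suppose that at every level the product*

$$
e_xe_y=\sum_zt_{\mathcal M}(x,y,z)\,e_z
$$

*is commutative and associative. Then every function $f:\mathbf F_q^n\to\mathbf C$ satisfying*

$$
f(x)f(y)=\sum_zt_{\mathcal M}(x,y,z)f(z)\qquad\text{for all }x,y
$$

*has conductor $\mathbf c(f)\ll c(\mathcal M)$.*

*Proof.* The operators attached to $\mathcal M$ are the transposes of the multiplication operators, so they commute. We have $T_sf=f(s)f$. ∎

This covers all commutative algebras in Kontsevich's category $\mathcal C_{\mathbf F_q}$ [Ko, §2.2]. Their underlying schemes can be cut into pieces and embedded in an affine space. Their structure constants are differences of point counts, hence traces of complexes $R\pi_!\bar{\mathbf Q}_\ell\oplus R\pi'_!\bar{\mathbf Q}_\ell[1]$. If the algebra is defined over $\mathbf Z$, the bound is independent of the characteristic.

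### 5.3. Characters of algebraic groups

Lusztig [Lu2, §13] pointed out that one cannot expect a complete theory of character sheaves for groups that are neither reductive nor nilpotent. In his example, a character is a difference of two intersection complexes. The next result shows that boundedly many always suffice. For connected commutative groups, a bound for the complexity of character sheaves is proved in [FFK].

We view $\mathrm{GL}_r$ inside $\mathbf A^{r^2}$ and extend functions by zero.

**Corollary 5.3.** *Let $H\subset G$ be closed subgroups of $\mathrm{GL}_r$ over $\mathbf F_q$, defined by equations of degree at most $D$. Let $\chi$ be an irreducible character of $G(\mathbf F_q)$. Then the functions*

$$
\chi\qquad\text{and}\qquad g\mapsto\sum_{u\in H(\mathbf F_q)}\chi(gu)
$$

*have conductor bounded in terms of $r$ and $D$ only. The same holds for $\chi\circ\gamma$, if $\gamma:\mathbf A^1\to G$ is a polynomial map of degree at most $D$.*

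*Proof.* For $s,x$ in $G$, put

$$
(T_s\varphi)(x)=\sum_{g}\varphi(xgsg^{-1}),
$$

where $g$ runs over the points of $G$ at the given level. Put $(T_s\varphi)(x)=0$ otherwise. These operators are given by central elements of the group algebra, so they commute.

Their kernel is the direct image with compact support of the constant sheaf on an affine variety. This variety is defined by the equations of $G$ for $s,x,g$, together with

$$
yg=xgs,\qquad z\det(sxg)=1 .
$$

We may take the equations of $G$ to be linearly independent, so their number is bounded. By Proposition 4.1(1), the complexity of the kernel is bounded in terms of $r$ and $D$. Finally,

$$
T_s\chi=\frac{|G(\mathbf F_q)|}{\chi(1)}\,\chi(s)\,\chi,
$$

and Theorem 2.3 applies. For the other two functions, use the commuting families $\sum_{u\in H}T_{su}$ and $T_{\gamma(s)}$. ∎

There is no condition of connectedness, reductivity or characteristic. The corollary applies to $\mathrm{GL}_r(\mathbf F_q[t]/t^e)$, to parabolic subgroups, and to the spherical functions of all Gelfand pairs of linear algebraic groups over $\mathbf F_q$. It requires no classification of the characters.

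## 6. Setting up the proof

We may assume that $\mathcal K\ne0$. A *word* is a tuple $w=(\sigma_1,\dots,\sigma_r)$ of admissible sheaves, which are its *letters*. Put

$$
c(w)=\prod_ic(\sigma_i),\qquad t_{w,m}=t_{\sigma_1,m}\otimes\cdots\otimes t_{\sigma_r,m}.
$$

Recall the functions $h_{r,m}$ of (3.1). The proof rests on the following three facts.

**Proposition 6.1.** *There are a positive integer $C\ll c(\mathcal K)$, a real number $A$, and finite sets $\mathcal W_r$ of words of length $r$, such that the following hold for all $r,m\ge1$.*

1. *We have*
$$
h_{r,m}=\sum_{\lambda\in\Lambda_m}\mu_m(\lambda)\,\lambda^{\otimes r}.
$$
2. *We have*
$$
h_{r,m}=\sum_{w\in\mathcal W_r}a_m(w)\,t_{w,m}
$$
*for certain complex numbers $a_m(w)$. For each $w\in\mathcal W_r$, there are infinitely many $m$, divisible by the periods of its letters, with $a_m(w)\neq0$. The set $\mathcal W_r$ is stable under replacing any one letter $\sigma$ by $F^*\sigma$.*
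3. *We have*
$$
\sum_{w\in\mathcal W_r}c(w)\le AC^r .
$$

We now deduce Theorem 2.4. The next lemma compares the two expansions.

**Lemma 6.2.** *Let $\lambda\in\Lambda_m$. There is $d\ge0$ with the following property. Let $r\ge1$, and let $\phi_1,\dots,\phi_r$ be linear forms on the space of functions on $S(\mathbf F_{q^m})$, none vanishing at $\lambda$. Then there are $j\le d$ and $(\sigma_1,\dots,\sigma_{r+j})\in\mathcal W_{r+j}$ such that $\phi_i(t_{\sigma_i,m})\ne0$ for $1\le i\le r$.*

*Proof.* Choose a polynomial $P$ on this space that equals $1$ at $\lambda$ and vanishes at the other elements of $\Lambda_m$. Let $d$ be its degree. Then

$$
\sum_{\lambda'\in\Lambda_m}\mu_m(\lambda')\,\phi_1(\lambda')\cdots\phi_r(\lambda')\,P(\lambda')\ne0 .
$$

The same holds with $P$ replaced by one of its monomials $\phi_{r+1}\cdots\phi_{r+j}$. By Proposition 6.1(1), the form $\phi_1\otimes\cdots\otimes\phi_{r+j}$ does not vanish at $h_{r+j,m}$. By Proposition 6.1(2), it does not vanish at some $t_{w,m}$ with $w\in\mathcal W_{r+j}$. ∎

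**Step 1. A finite set of sheaves accounts for all levels.** Let $\Sigma$ be the set of admissible $\sigma$ with $c(\sigma)e(\sigma)\le C$. It is finite by Lemma 4.2(2). We claim that every $\lambda\in\Lambda_m$ lies in the span of the $t_{\sigma,m}$ with $\sigma\in\Sigma$.

Let $(\sigma_1,\dots,\sigma_r)\in\mathcal W_r$. Applying powers of $F^*$ to its letters gives $\prod e(\sigma_i)$ distinct words of $\mathcal W_r$, all with the same complexity. By Proposition 6.1(3),

$$
\prod_{i=1}^rc(\sigma_i)e(\sigma_i)\le AC^r. \tag{6.1}
$$

Suppose that the claim fails for $\lambda$. Choose a linear form $\phi$ that vanishes on the span but not at $\lambda$, and apply Lemma 6.2 with $\phi_1=\dots=\phi_r=\phi$. We obtain a word of length at most $r+d$ with $r$ letters outside $\Sigma$. Then (6.1) gives $(C+1)^r\le AC^{r+d}$, which is false for large $r$.

**Step 2. Every word comes from one eigenvalue.** Fix $w\in\mathcal W_r$. Choose $m$, divisible by the periods of the letters of $w$, with $a_m(w)\ne0$. Take it so large that Lemma 4.2(1) applies to the union of $\Sigma$ and the set of letters of $\mathcal W_r$. There are infinitely many such $m$.

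By Step 1, each $\lambda\in\Lambda_m$ has a unique expansion in the non-zero $t_{\sigma,m}$ with $\sigma\in\Sigma$. Let $J(\lambda)\subset\Sigma$ be the set of sheaves with non-zero coefficient. Compare the coefficients of $t_{w,m}$ in Proposition 6.1(1) and (2). We find that

$$
\text{all the letters of } w \text{ lie in } J(\lambda), \text{ for some } \lambda\in\Lambda_m. \tag{6.2}
$$

In particular, all letters of all the sets $\mathcal W_r$ belong to $\Sigma$.

**Step 3. The bound at large levels.** Let $m$ be large enough that Lemma 4.2(1) applies to $\Sigma$, and let $\lambda\in\Lambda_m$. For $\sigma\in J(\lambda)$, choose a linear form $\phi_\sigma$ with $\phi_\sigma(t_{\tau,m})=\delta_{\sigma,\tau}$ for all $\tau\in\Sigma$. Then $\phi_\sigma(\lambda)\ne0$.

Apply Lemma 6.2 to sequences of these forms. Since all letters belong to $\Sigma$, every word in $J(\lambda)^r$ is the beginning of a word in some $\mathcal W_{r+j}$ with $j\le d$. Therefore

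$$
\Big(\sum_{\sigma\in J(\lambda)}c(\sigma)\Big)^r\le\sum_{j=0}^d\ \sum_{w\in\mathcal W_{r+j}}c(w)\le(d+1)AC^{r+d}.
$$

Taking $r$-th roots and letting $r\to\infty$ gives

$$
\sum_{\sigma\in J(\lambda)}c(\sigma)\le C. \tag{6.3}
$$

**Step 4. Return to every level.** Let $\mathcal J$ consist of the sets of letters of the words in $\bigcup_r\mathcal W_r$. These are subsets of $\Sigma$, so $\mathcal J$ is finite. Parts (1) and (3) of Theorem 2.4 follow from (6.2) and (6.3).

For part (2), let $m\geq1$ be arbitrary and let $\lambda\in\Lambda_m$. Lemma 6.2 shows that $\mathcal J$ is not empty. Suppose that, for every $J\in\mathcal J$, the function $\lambda$ is outside the span of the $t_{\sigma,m}$ with $\sigma\in J$. Choose a linear form $\phi_J$ vanishing on this span but not at $\lambda$.

Apply Lemma 6.2 to the finite sequence $(\phi_J)_{J\in\mathcal J}$. We obtain a word $w$ in some $\mathcal W_r$ which, for each $J\in\mathcal J$, has a letter outside $J$. This is absurd when $J$ is the set of letters of $w$.

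Theorems 2.3 and 2.4 thus follow from Proposition 6.1.

## 7. Proposition 6.1: proof of (1)

Since $\mathcal K$ is defined over $\mathbf F_q$, we have $t_{\mathcal K}(Fs,Fx,Fy)=t_{\mathcal K}(s,x,y)$ at every level. Hence

$$
\Pi T_{Fs}=T_s\Pi. \tag{7.1}
$$

It follows that $\Pi V_\lambda=V_{\lambda\circ F}$. Only the spaces $V_\lambda$ with $\lambda\circ F=\lambda$ contribute to the trace (3.1).

On such a space, the operators $T_s-\lambda(s)$ are nilpotent and commute. They generate a nilpotent ideal $I$ in the algebra generated by the $T_s$, and $\Pi$ normalizes $I$ by (7.1). The filtration $(I^jV_\lambda)_j$ is stable under $\Pi$, and $T_s$ acts on its graded pieces as $\lambda(s)$. So the contribution of $V_\lambda$ is $\mu_m(\lambda)\lambda(s_1)\cdots\lambda(s_r)$, as required. ∎

## 8. Proposition 6.1: proof of (2)

On $S^r\times X^r$, use coordinates $s_1,\dots,s_r,x_1,\dots,x_r$, and put $x_0=Fx_r$. Let $\pi$ be the projection to $S^r$, and define the mixed complex

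$$
\mathcal H_r=R\pi_!\Big(\bigotimes_{i=1}^r\mathcal K(s_i,x_{i-1},x_i)\Big).
$$

By the trace formula, its trace function at level $m$ is $h_{r,m}$.

By commutativity, $h_{r,m}$ is symmetric. Cyclicity of the trace and (7.1) give

$$
\operatorname{tr}(T_{Fs_1}T_{s_2}\cdots T_{s_r}\Pi)=\operatorname{tr}(T_{s_2}\cdots T_{s_r}\Pi T_{Fs_1})=\operatorname{tr}(T_{s_2}\cdots T_{s_r}T_{s_1}\Pi).
$$

So $h_{r,m}$ is invariant under each $F_i$. A class in the Grothendieck group is determined by its trace functions at all levels [Lau, 1.1.2]. Hence $[F_i^*\mathcal H_r]=[\mathcal H_r]$ for every $i$.

Write $[\mathcal H_r]=\sum_Bn_B[B]$, where $B$ runs over the simple perverse sheaves over $\mathbf F_q$. Each $F_i^*$ permutes the finitely many $B$ with $n_B\ne0$. It therefore permutes the finite set of their geometric simple constituents. By Lemma 4.3, each of these constituents has the form $\sigma_1\boxtimes\cdots\boxtimes\sigma_r$, with every $\sigma_i$ periodic. Let $\mathcal W_r$ be the set of tuples so obtained. It is stable under applying $F^*$ to one letter.

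The $\sigma_i$ are admissible. Indeed, each $B$ is pure [BBD, 5.3.4]. Restricting to a slice through general points of the other factors shows that $\sigma_i$, with any Weil structure, is pure on its lisse locus. It is then pure by [BBD, 5.3.2], and a constant twist makes its weight $0$.

Let $w\in\mathcal W_r$, and let $e$ be the least common multiple of the periods of its letters. Suppose that $B$ contains $w$ geometrically. By [BBD, 5.3.9], $B$ is induced from a geometrically simple sheaf over $\mathbf F_{q^e}$. This sheaf is the external product of the letters of $w$, with Frobenius multiplied by a scalar $\alpha_{B,w}\ne0$. The pair $(w,\alpha_{B,w})$ determines $B$.

The trace function of $B$ at level $m$ vanishes if $e\nmid m$. If $e\mid m$, it equals $\sum_{w'}\alpha_{B,w'}^{m/e}\,t_{w',m}$, summed over the geometric constituents $w'$ of $B$. We obtain the required expansion with $a_m(w)=0$ for $e\nmid m$, and

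$$
a_m(w)=\sum_{B\text{ containing }w}n_B\,\alpha_{B,w}^{m/e}\qquad(e\mid m).
$$

The $\alpha_{B,w}$ are distinct and the $n_B$ are not all zero. By the Vandermonde determinant, $a_m(w)\ne0$ for infinitely many multiples $m$ of $e$. ∎

## 9. Proposition 6.1: proof of (3)

Apply Lemma 4.4 successively to the $r$ factors of $S^r$. This gives algebraically closed fields

$$
\bar{\mathbf F}_q=k_0\subset k_1\subset\dots\subset k_r=\Omega
$$

and complexes $\mathcal G^{(i)}$ on $S_{k_i}$. The functor

$$
\Psi(A)=R\Gamma_c\big(S^r_\Omega,\ A\otimes(\mathcal G^{(1)}\boxtimes\cdots\boxtimes\mathcal G^{(r)})\big)
$$

is exact for the perverse t-structure on complexes over $\bar{\mathbf F}_q$.

Consequently $\dim\Psi(\mathcal H_r)$ is the sum of $\dim\Psi(P)$ over all simple constituents $P$ of all perverse cohomology sheaves of $\mathcal H_r$, counted with multiplicity. Every $w\in\mathcal W_r$ gives such a constituent. The Künneth formula and Lemma 4.4(2) then yield

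$$
\sum_{w\in\mathcal W_r}c(w)\le(n+1)^r\dim\Psi(\mathcal H_r). \tag{9.1}
$$

To bound the right side, we integrate over the parameters first. Let $\mathcal K_i$ be the direct image with compact support of $\mathcal K\otimes\mathcal G^{(i)}$ on $(X\times X)_\Omega$. Write $*$ for the composition of kernels:

$$
(A*A')(x,z)=Rp_!\big(A(x,y)\otimes A'(y,z)\big),\qquad p(x,y,z)=(x,z).
$$

Put $\gamma(x)=(Fx,x)$. Proper base change and the projection formula give

$$
\Psi(\mathcal H_r)\simeq R\Gamma_c\big(X_\Omega,\ \gamma^*(\mathcal K_1*\cdots*\mathcal K_r)\big).
$$

Each operation now takes place in a dimension that depends only on $n$ and $N$. By Proposition 4.1(1), there are constants $C_1,C_2\geq1$ depending only on $n$ and $N$, and a constant $A$ depending on $N$ and $q$, such that

$$
c(\mathcal K_i)\le C_1c(\mathcal K),\qquad c(M*M')\le C_2\,c(M)c(M'),\qquad c(\gamma^*M)\le A\,c(M)
$$

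for all complexes $M,M'$ on $(X\times X)_\Omega$. Hence

$$
\dim\Psi(\mathcal H_r)\le A\,\big(C_1C_2\,c(\mathcal K)\big)^r .
$$

With (9.1), this proves (3) for $C=\lceil(n+1)C_1C_2\rceil\,c(\mathcal K)$. The proofs of Proposition 6.1 and of Theorems 2.3 and 2.4 are complete. ∎

## 10. Two special examples

### 10.1. Translations

Let $S=X=\mathbf A^1$ and $(T_s\varphi)(x)=\varphi(x+s)$. Then $h_{r,m}$ counts the solutions in $\mathbf F_{q^m}$ of $y-y^q=s_1+\dots+s_r$. Thus

$$
h_{r,m}(s_1,\dots,s_r)=\sum_{a\in\mathbf F_q}\ \prod_{i=1}^r\psi\big(a\operatorname{Tr}_{\mathbf F_{q^m}/\mathbf F_q}s_i\big).
$$

The set $\mathcal W_r$ consists of $q$ words, each repeating a single Artin–Schreier sheaf. So the factor $A$ must grow with $q$, and no fixed value of $r$ would give a uniform bound in Step 3.

### 10.2. Multiples of one operator

Let $T$ be the operator attached to any mixed kernel on $X\times X$. Let $\sigma$ be a geometrically simple perverse sheaf of weight $0$ on $S$. The operators $T_s=t_\sigma(s)T$ commute, and their eigenvalues are $\alpha t_\sigma$, where $\alpha$ runs over the spectrum of $T$. The coefficients in Theorem 2.3 can therefore be eigenvalues of an arbitrary matrix of traces.

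When $N=0$ and $T=1$, we get $\lambda=t_\sigma$. Proposition 4.1(2) shows that $\mathbf c(\lambda)=c(\sigma)=c(\mathcal K)$ as soon as $q/c(\sigma)^4$ is large. The linear dependence on $c(\mathcal K)$ in Theorem 2.3 is thus optimal.
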